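\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{convention}{Convention}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}

\title{Hyperbolic $3$-Manifolds with Two Unbounded Places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed hyperbolic $3$-manifold is arithmetic exactly when its fundamental group is unbounded at only one place of its invariant trace field. We allow a second unbounded place, and show that the resulting manifolds of Heegaard genus at most $g$ fall into finitely many commensurability classes. Neither the field, its degree nor the second place is fixed. In particular, this holds for manifolds with integral traces and cubic invariant trace field.

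We prove the corresponding result for cyclic commensurability of surface bundles.
\end{abstract}

\maketitle

\section{Introduction}

By rigidity, the traces of a closed hyperbolic $3$-manifold are algebraic numbers. One may ask whether a manifold can be complicated while both its topology and its arithmetic remain simple. Bowditch, Maclachlan and Reid \cite{BMR} proved that the closed arithmetic surface bundles with a given fibre and with invariant trace field of bounded degree form finitely many cyclic commensurability classes. Biringer and Souto \cite{BS} proved that closed arithmetic $3$-manifolds of bounded rank, with injectivity radius bounded below, form finitely many commensurability classes. The auxiliary hypotheses have recently been removed by Cheetham-West, Lee and Miller \cite{CLM} for bundles, and by Zevenbergen \cite{Ze} for manifolds of bounded rank.

The question makes sense without arithmeticity. \emph{Do the hyperbolic surface bundles with a given fibre, or the hyperbolic $3$-manifolds of a given Heegaard genus, whose trace fields have bounded degree, form finitely many commensurability classes?} Questions of this kind were studied by Long and Reid \cite{LR} for once-punctured torus bundles, and by Jeon \cite{Je} for manifolds of bounded volume. The difficulty is that a geodesic of bounded length might have a trace with a huge Galois conjugate or a huge denominator. We know of no earlier result which excludes this for closed non-arithmetic manifolds of bounded genus and unbounded volume. We do not answer the question in full. We settle its first non-arithmetic case, in which no bound on the degree is needed.

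Let $M=\Gamma\backslash\h^3$ be closed and orientable, with invariant trace field $k$. We say that $\Gamma$ is \emph{bounded} at a place $u$ of $k$ if the numbers $|\tr^2\gamma|_u$, $\gamma\in\Gamma$, are bounded. The group is always unbounded at the place $v_0$ given by $k\subset\C$, and $M$ is arithmetic exactly when it is bounded at all the others \cite[Theorem 8.3.2]{MR}. We call $M$ a \emph{two-place manifold} if $\Gamma$ is unbounded at no more than two places, finite or infinite.

\begin{theorem}\label{Main}
For each $g$, the two-place manifolds of Heegaard genus at most $g$ fall into finitely many commensurability classes.
\end{theorem}

\begin{theorem}\label{Bundles}
For each $g\geq2$, the surface bundles with fibre of genus $g$ which are two-place manifolds fall into finitely many cyclic commensurability classes.
\end{theorem}

Counting places gives the following consequence.

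\begin{corollary}
The conclusions of both theorems hold for the closed orientable hyperbolic $3$-manifolds which have either
\begin{itemize}
\item integral traces and a cubic or totally complex quartic invariant trace field, or
\item a quadratic invariant trace field and squared traces that are integral away from one prime ideal, which may depend on the manifold.
\end{itemize}
\end{corollary}

\begin{remark}
Arithmetic manifolds are two-place manifolds, so Theorem \ref{Bundles} contains the finiteness theorem for closed arithmetic bundles. For arithmetic manifolds the result of \cite{Ze} is stronger than Theorem \ref{Main}, since it assumes only a bound on rank. Our proof does not use \cite{CLM} or \cite{Ze}.
\end{remark}

\subsection{Sketch of the Paper}

The main task is to bound the holonomy at the second place. If there is no bound, then a geometric limit of our manifolds acts on an $\R$-tree, by the construction of Morgan and Shalen \cite{MS}, Bestvina \cite{Be} and Paulin \cite{Pau}. In Section \ref{SecProduct} we derive an inequality from the product formula, which forces this action to be Lipschitz and to have abelian arc stabilisers. In Section \ref{SecGrowth} we show that the thick part of the limit has polynomial growth.

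Sections \ref{SecFill} and \ref{SecTree} show that these properties are incompatible. This step plays the part that the exclusion of small actions plays in Otal's proof of Thurston's double limit theorem \cite{Ot}, but our groups need not be finitely generated. In Section \ref{SecBound} we deduce Theorem \ref{Main}, and in Section \ref{SecFibred} we treat bundles.

\section{Traces and the Product Formula}\label{SecProduct}

Let $M=\Gamma\backslash\h^3$ be a two-place manifold, and choose a place $v\neq v_0$ such that $\Gamma$ is bounded away from $v_0$ and $v$. We use the usual absolute values at the infinite places. We normalise those at the finite places so that $\prod_u|\theta|_u^{n_u}=1$ for $\theta\in k^\times$, where $n_u=2$ if $u$ is complex and $n_u=1$ otherwise. Let $m$ be the number of infinite places other than $v_0$ and $v$, so that $[k:\Q]\leq2(m+2)$.

Recall from \cite[Chapter 3]{MR} that $\Gamma$ is conjugate into $\PSL(2,\overline\Q)$, and that $k$ contains the traces of the commutator subgroup of $\Gamma$. Suppose that $\Gamma$ is bounded at $u$. Taking powers shows that all eigenvalues have absolute value $1$ at $u$, so if $u$ is finite then all traces have absolute value at most $1$. If $u$ is infinite, the corresponding Galois conjugate of $\Gamma$ is irreducible and has bounded traces. Its preimage in $\SL(2,\C)$ is therefore bounded, and so is conjugate into $\SU(2)$.

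\begin{defn}[The Space at $v$]
Let $\C_v\supset\overline\Q$ be the completed algebraic closure of $k_v$. Let $K_v<\SL(2,\C_v)$ be $\SU(2)$ if $v$ is infinite, and the group of integral matrices if $v$ is finite. We put
\[X_v=\SL(2,\C_v)/K_v,\qquad d(hK_v,h'K_v)=2\log\|h^{-1}h'\|,\]
where $\|\cdot\|$ is the operator norm. The space $X_v$ is either $\h^3$ or a dense subset of an $\R$-tree, and $\Gamma$ acts on it by isometries.
\end{defn}

To avoid any dependence on the degree we use an almost law, as Chen, Hurtado and Lee \cite{CHL} do in their proof of the height gap theorem.

\begin{theorem}[Thom \cite{Th}]
There is a non-trivial word $w$ in the free group of rank two such that $|\tr w(a,b)-2|\leq\frac12$ for all $a,b\in\SU(2)$.
\end{theorem}

We fix such a word. Setting $a=1$ or $b=1$ shows that its exponent sums vanish, so it lies in the commutator subgroup. For $x\in\h^3$ we write
\[L_\rho(x)=\{\gamma\in\Gamma : d(x,\gamma x)\leq\rho\}.\]

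\begin{lemma}\label{Liouville}
There is a constant $C_0$, depending only on $w$, with the following property. Suppose that $a,b\in L_\rho(x)$ and $w(a,b)\neq1$, and that $a$ and $b$ move each of the points $p,q\in X_v$ by at most $s$. Then
\[d(p,q)+m\leq C_0(s+\rho+1).\]
\end{lemma}

\begin{proof}
Put $\theta=\tr w(a,b)-2\in k$. As $\Gamma$ has no parabolics, $\theta\neq0$. Below, $C$ denotes constants depending only on $w$. Conjugating $x$ to the base point of $\h^3$ shows that $\log|\theta|_{v_0}\leq C(\rho+1)$. At the places other than $v_0$ and $v$ we have $|\theta|_u\leq1$, and $|\theta|_u\leq\frac12$ at the $m$ infinite ones.

By the Cartan decomposition we may conjugate in $\SL(2,\C_v)$ so that $p=K_v$ and $q=\operatorname{diag}(t,t^{-1})K_v$, where $2\log|t|_v=d(p,q)$. The bound at $p$ shows that the entries of $a$ and $b$ have absolute value at most $e^{s/2}$. The bound at $q$ shows that their lower left entries $c_a,c_b$ have absolute value at most $e^{s/2-d(p,q)}$.

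Over any commutative ring, $w$ has trace $2$ on upper triangular matrices of determinant one. Hence $\theta=c_aP+c_bQ$, for fixed integer polynomials $P,Q$ in the entries of $a$ and $b$. It follows that $\log|\theta|_v\leq C(s+1)-d(p,q)$. The product formula now gives
\[0\leq2C(\rho+1)+2C(s+1)-d(p,q)-m\log2.\qedhere\]
\end{proof}

\section{Growth of the Thick Part}\label{SecGrowth}

In Sections \ref{SecGrowth}--\ref{SecTree} a \emph{Kleinian group} is a torsion-free discrete subgroup of $\PSL(2,\C)$, not necessarily finitely generated. We refer to \cite{BP} for Margulis' Lemma and for geometric limits.

Fix a small $\epsilon\in(0,\frac1{10})$. A point of $\h^3$ is \emph{thick} if every non-trivial element of the group moves it by more than $\epsilon$. Let $Z$ be the set of thick points and let $\B$ be the family of components of its complement. Each member of $\B$ is a closed horoball, a closed tube about a geodesic, or a geodesic. The set $Z$ is open and connected, and its closure contains every point that is moved by at least $\epsilon$ by all non-trivial elements.

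We take $\epsilon$ so small that \emph{distinct members of $\B$ are at least $100$ apart}. This is possible uniformly in the group. Indeed, if $\gamma\neq1$ moves $x$ by at most $\epsilon$ and $d(x,y)\leq100$, then the points $\gamma^jy$ with $0\leq j\leq1/\epsilon$ lie within $201$ of $y$. For small $\epsilon$ two of them are closer than the Margulis constant. So any element which moves $y$ by at most $\epsilon$ lies in the same maximal abelian subgroup as $\gamma$.

\begin{defn}[Net Graph]
Let $Y$ be an $\frac\epsilon2$-separated subset of $\Gamma\backslash Z\subset\Gamma\backslash\h^3$. Its \emph{net graph} has vertex set $Y$, with two vertices joined when their distance in $\Gamma\backslash\h^3$ is less than $300$.
\end{defn}

The preimage of $Y$ in $\h^3$ is also $\frac\epsilon2$-separated, so net graphs have valence at most a universal constant $\Delta$.

\begin{defn}[Width]
A finite graph has \emph{width} at most $j$ if there is a sequence of sets of vertices, running from the empty set to the set of all vertices, such that consecutive sets differ in at most one vertex and each set is joined to its complement by at most $j$ edges.
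\end{defn}

Width does not increase on passing to subgraphs. The next lemma uses straightened sweepouts in the manner of Bachman, Cooper and White \cite{BCW}.

\begin{lemma}\label{Width}
The net graphs of closed orientable hyperbolic $3$-manifolds $M$ of Heegaard genus at most $g$ have width bounded in terms of $g$.
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $g$. Fix a triangulation of the genus $g$ handlebody with one vertex on its boundary, and use it on both sides of a Heegaard splitting, with the boundary vertices coinciding. The two triangulations of the Heegaard surface are related by flips \cite{Ha}, and each flip contributes a singular tetrahedron. List the tetrahedra of the first handlebody, then those of the flips, then those of the second handlebody, and straighten them all. We obtain a mod $2$ fundamental cycle $\sigma_1+\dots+\sigma_N$ in which the boundary of every partial sum consists of boundedly many geodesic triangles.

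Let $A_j\subset M$ be the set covered an odd number of times by $\sigma_1,\dots,\sigma_j$. Up to null sets, $A_0=\emptyset$ and $A_N=M$. Geodesic triangles and tetrahedra have bounded area and volume. Hence $\partial A_j$ has bounded area, and $A_j$ differs from $A_{j+1}$ by a set of bounded volume.

For $y\in Y$ let $u_j(y)$ be the proportion of the ball $B(y,\frac\epsilon4)$ that lies in $A_j$. These balls are embedded and disjoint. Put $S_j=\{y:u_j(y)>\frac12\}$. Call $y$ \emph{$j$-mixed} if $\frac14\leq u_j(y)\leq\frac34$, or if $y$ lies on an edge joining $S_j$ to its complement. In the ball of radius $301$ about a lift of such a point, both the preimage of $A_j$ and its complement have volume bounded below. By the relative isoperimetric inequality, this ball contains a definite area of the preimage of $\partial A_j$. A point of $\h^3$ lies within $301$ of boundedly many lifts of points of $Y$. Summing the areas, we see that there are boundedly many $j$-mixed points.

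Thus boundedly many edges leave $S_j$. A point at which $S_j$ and $S_{j+1}$ differ is either $j$-mixed or satisfies $|u_{j+1}(y)-u_j(y)|\geq\frac14$, so there are boundedly many such points. Passing from $S_j$ to $S_{j+1}$ one vertex at a time proves the lemma.
\end{proof}

The three-branch argument below is a version of one due to Parsons \cite{Par}.

\begin{lemma}\label{Poly}
In a graph of width at most $j$ and valence at most $\Delta$, a ball of radius $n$ has at most $(4\Delta(n+1))^j$ vertices.
\end{lemma}

\begin{proof}
By passing to a spanning tree of the ball, it suffices to bound the size of a rooted tree of depth at most $n$. We use induction on $j$, the case $j=0$ being clear. Call a vertex \emph{heavy} if the subtree consisting of it and its descendants has width exactly $j$.

Suppose that three heavy vertices have disjoint subtrees $T_1,T_2,T_3$, and take a sequence of sets showing that the whole tree has width at most $j$. Call $T_i$ \emph{empty} or \emph{full} when it misses or lies in the current set. Consider the last time at which at least two of the $T_i$ are empty, and the first later time at which at least two are full. Some $T_i$ is empty at the former time and full at the latter. At a time strictly between them, $j$ of its edges are cut. No other edge is then cut, so the other two subtrees are both empty or both full. This contradicts the choice of the two times.

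Hence the heavy vertices lie on at most two paths from the root, and number at most $2(n+1)$. Removing them leaves at most $2\Delta(n+1)$ subtrees, each of width at most $j-1$, and the bound follows.
\end{proof}

Let $\Gamma_n$ be Kleinian groups for which a fixed point $o\in\h^3$ is thick. After passing to a subsequence, they converge geometrically to a Kleinian group $\Gamma_\infty$. Each $\gamma\in\Gamma_\infty$ is a limit of \emph{approximants} $\gamma_n\in\Gamma_n$. These are unique for large $n$, and $(\gamma\gamma')_n=\gamma_n\gamma_n'$ for large $n$.

\begin{corollary}\label{Limit}
Suppose that the manifolds $\Gamma_n\backslash\h^3$ are closed, of Heegaard genus at most $g$. Then every net graph of $\Gamma_\infty$ has polynomial growth, and $\Gamma_\infty$ is non-elementary.
\end{corollary}

\begin{proof}
Take a net graph on an $\epsilon'$-separated set with $\epsilon'>\frac\epsilon2$. Any finite subgraph of it is a subgraph of a net graph of $\Gamma_n$ for large $n$. So Lemmas \ref{Width} and \ref{Poly} bound the size of its balls by a fixed polynomial in the radius. The same follows for any net graph, because the proof of Lemma \ref{Width} applies equally to $\frac\epsilon4$-separated sets, using balls of radius $\frac\epsilon8$.

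If $\Gamma_\infty$ were elementary, its quotient would contain embedded balls of arbitrarily large radius. A maximal $\epsilon$-separated set has exponentially many points in such a ball, which contradicts the uniform polynomial bound.
\end{proof}

\begin{corollary}\label{Pair}
There is $R_0=R_0(g)$ such that, for every closed orientable hyperbolic $3$-manifold of Heegaard genus at most $g$ and every thick point $x$, there are $a,b\in L_{R_0}(x)$ with $w(a,b)\neq1$.
\end{corollary}

\begin{proof}
Otherwise take counterexamples with $R_0=n$, based at $o$. A geometric limit of them is non-elementary, so it contains a free group $\langle a,b\rangle$ of rank two. The approximants $a_n,b_n$ have bounded displacement at $o$, and $w(a_n,b_n)\neq1$ for large $n$. This is a contradiction.
\end{proof}

\section{Filling Curves with Weights}\label{SecFill}

We need a linear isoperimetric inequality in which length is weighted and the thin part costs nothing. The proof is a form of Dehn's algorithm. We write $N_r$ for a closed $r$-neighbourhood.

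\begin{defn}[Weight]
A \emph{weight} is a Borel function $\omega:Z\to(0,\infty)$ such that $\omega(x)\leq1.01\,\omega(y)$ whenever $d(x,y)\leq200$. The \emph{thick length} of a curve $c$ is the length of its part in $Z$, and $\|c\|$ is the integral of $\omega$ over this part.
\end{defn}

We use two standard inequalities in $\h^3$. The first is the four point condition
\begin{equation}\label{Four}
d(x,y)+d(z,o)\leq\max\{d(x,z)+d(y,o),\ d(y,z)+d(x,o)\}+2.
\end{equation}
For the second, let $x'$ be the nearest point to $x$ in a closed convex set $B$, and let $b\in B$. Then $\cosh d(x,b)\geq\cosh d(x,x')\cosh d(x',b)$, and so
\begin{equation}\label{Convex}
d(x,b)\geq d(x,x')+d(x',b)-2.
\end{equation}

\begin{lemma}\label{Fill}
For every closed piecewise smooth curve $c$ in $\h^3$ there are finitely many points $y_i\in Z$, with $\sum_i\omega(y_i)\leq\|c\|$, such that $c$ is null-homotopic in
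\[N_{200}(c\cap Z)\ \cup\ \bigcup_{B\in\B}N_1(B)\ \cup\ \bigcup_iN_{200}(y_i).\]
\end{lemma}

\begin{proof}
A \emph{move} replaces a subarc of length at most $60$, starting at a point $x$, by a path in $N_{60}(x)$ with the same endpoints, and lowers the thick length by at least $2$. For each move we record a point $y\in Z$ of the old subarc. The homotopy takes place in $N_{120}(y)$. If $\mu$ is the infimum of $\omega$ on $N_{60}(x)\cap Z$, then the move lowers $\|c\|$ by at least $(2-0.58)\mu\geq\omega(y)$. Only finitely many moves can be made, as each lowers the thick length by $2$. It therefore suffices to show that we can always either finish or make a move.

Suppose that $c$ lies in $Z$ and has length less than $60$. Then it lies within $30$ of any one of its points. So it contracts in the $200$-neighbourhood of the last recorded point or, if no move has been made, in $N_{200}(c\cap Z)$.

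Suppose next that $c$ does not lie in $Z$, and call its maximal open subarcs in $Z$ \emph{excursions}. If no excursion is longer than $2$, then $c$ lies in one convex set $N_1(B)$, and we finish. Otherwise, each arc between consecutive excursions longer than $2$ lies in some $N_1(B)$ and has its endpoints in $B$. We straighten it to a geodesic segment in $B$, possibly a point, which we call a \emph{passage}. This increases neither $\|c\|$ nor the thick length. A remaining excursion shorter than $60$ has both endpoints in the same $B$, and straightening it is a move.

We may thus assume that either $c$ lies in $Z$ and has length at least $60$, or it alternates between passages and excursions of length at least $60$. Parametrise $c$ periodically by arc length, so that $c(0)$ is farthest from a fixed point $o$. By convexity of distance, we can arrange that $0$ is not in the interior of a passage. By \eqref{Four},
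\begin{equation}\label{Window}
d(c(-s),c(s))\leq s+2\qquad(s\geq0).
\end{equation}

If $c(s)\in Z$ whenever $10\leq|s|\leq30$, then $c|_{[-30,30]}$ has thick length at least $40$. Its endpoints are at most $32$ apart, so straightening it is a move.

Otherwise, after reversing $c$ if necessary, some $s\in[10,30]$ lies in a passage, contained in some $B$. This passage starts at a time $t\in[0,s]$. The preceding excursion has length at least $60\geq s+t$, so $c|_{[-s,t]}$ has thick length $s+t$. Put $x=c(-s)$ and let $x'$ be its nearest point in $B$. Adding \eqref{Convex} for $b=c(t)$ and $b=c(s)$, and using \eqref{Window}, we obtain
\[(s+t)+(s+2)\geq2d(x,x')+(s-t)-4.\]
Hence $d(x,x')\leq\frac s2+t+3\leq s+t-2$. Replacing $c|_{[-s,t]}$ by $[x,x']\cup[x',c(t)]$ is therefore a move, since the second segment lies in $B$.
\end{proof}

\section{Actions on $\R$-Trees}\label{SecTree}

Let $\Gamma$ be a Kleinian group and let $V\subset Z$ be a maximal $\Gamma$-invariant $\epsilon$-separated set. Every point of $Z$ is at distance less than $\epsilon$ from $V$. As $Z$ is connected, any two points of $V$ are joined by a chain in $V$ with steps of length at most $1$.

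\begin{theorem}\label{Tree}
Suppose that the net graph on $\Gamma\backslash V$ has polynomial growth. Let $\Gamma$ act isometrically on an $\R$-tree $T$, so that the pointwise stabiliser of every non-degenerate arc is abelian. Suppose that there are an equivariant map $f:V\to T$ and a constant $A$ such that $d(f(x),f(y))\leq A$ whenever $d(x,y)\leq1$. Then every element of $\Gamma$ fixes a point of $T$.
\end{theorem}

Points of $T$ give walls in $\h^3$. We show that the walls satisfy a linear isoperimetric inequality, and also that they contain large pieces with small boundary. The second half is in the spirit of Plante's work on measured foliations \cite{Pl}.

\begin{proof}
Suppose that some $\gamma\in\Gamma$ has translation length $\ell>0$ on $T$. Constants in this proof may depend on all the data.

\emph{Step 1: Weights and walls.} For $x\in Z$, consider the points of $V$ at distance less than $\epsilon$ from $x$. Let $n(x)$ be the least distance, in the net graph, from their images to a fixed vertex. Then $\omega(x)=1.01^{-n(x)}$ is a $\Gamma$-invariant weight, and it is bounded away from zero on bounded sets.

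Let $E$ be the set of pairs $e=\{x,y\}\subset V$ with $0<d(x,y)\leq1$, which we now call \emph{edges}. The group $\Gamma$ acts freely on $E$. Put $\omega(e)=\omega(x)+\omega(y)$. By polynomial growth,
\begin{equation}\label{Sum}
\sum_{e\in\Gamma\backslash E}\omega(e)<\infty.
\end{equation}
Let $F_e$ be the set of points which lie in the Voronoi cells of both $x$ and $y$, and within $\frac12$ of $x$. It is a planar convex set of diameter at most $1$, so it has bounded perimeter. We regard it as a mod $2$ chain, which is zero unless $F_e$ is two-dimensional.

Replace $T$ by the convex hull of $f(V)$, which has countably many branch points. Call $p\in T$ \emph{generic} if it is neither a branch point nor in $f(V)$. In this case $T\setminus\{p\}$ has exactly two components. Let $I_e$ be the open segment between $f(x)$ and $f(y)$, which has length at most $A$. The \emph{wall} of a generic point $p$ is
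\[W_p=\{e\in E:p\in I_e\}.\]
It consists of the edges whose endpoints map to different sides of $p$.

\emph{Step 2: Counting crossings.} The complement of $\bigcup_BN_1(B)$ is connected. Choose in it a path $\alpha:\R\to\h^3$ with $\alpha(t+1)=\gamma\alpha(t)$, in general position with respect to the Voronoi cells. Its \emph{translates} are the proper paths $h\alpha$, indexed by $h\in\Gamma/\langle\gamma\rangle$. A ball of radius $201$ meets boundedly many translates. If it meets one, then its centre lies in a fixed bounded set modulo $\Gamma$. Hence there is $C_1$ such that
\begin{equation}\label{Meet}
N_{201}(y)\text{ meets at most }C_1\omega(y)\text{ translates, for each }y\in Z.
\end{equation}

The path $\alpha$ crosses a $\gamma$-periodic sequence of faces $F_{e_i}$, $i\in\mathbb Z$. The closures of the $I_{e_i}$ form a $\gamma$-periodic path in $T$ joining the two ends of the axis of $\gamma$. So a generic point $p$ of the axis lies in $I_{e_i}$ for a finite odd number of $i$. Let $e(p)$ be the first such edge. Choose $r\geq1$ so that $e_i$ and $e_j$ are within distance $r$ in $\h^3$ whenever $I_{e_i}$ meets $I_{e_j}$. We call two edges \emph{near} if they are within distance $r$.

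For $p$ generic and $e\in W_p$, let $\nu(e,p)$ be the number of $h\in\Gamma/\langle\gamma\rangle$ such that $h^{-1}p$ lies on the axis of $\gamma$ and $e=h\cdot e(h^{-1}p)$. The function $\nu$ is $\Gamma$-invariant. Unfolding onto the axis modulo $\langle\gamma\rangle$ gives
\begin{equation}\label{Mass}
\sum_{e\in\Gamma\backslash E}\int_{I_e}\nu(e,p)\,dp=\ell.
\end{equation}

\emph{Step 3: An isoperimetric inequality.} For $\Pi\subset W_p$, let $\partial\Pi$ be the set of edges of $\Pi$ which are near an edge of $W_p\setminus\Pi$. We claim that there is $C_2$ such that, for all generic $p$ and all finite $\Pi\subset W_p$,
\begin{equation}\label{Iso}
\sum_{e\in\Pi}\nu(e,p)\leq C_2\sum_{e\in\partial\Pi}\omega(e).
\end{equation}

Write $\beta=\sum_{e\in\partial\Pi}\omega(e)$ and $\Sigma=\sum_{e\in\Pi}F_e$. Inside $Z$, the boundaries of the $F_e$ lie on one-dimensional cells of the Voronoi decomposition. Around a general point of $Z$ on such a cell, an even number of faces belong to edges of $W_p$, and these edges are pairwise near. So the point can lie on $\partial\Sigma$ only if it lies on $\partial F_e$ for some $e\in\partial\Pi$. Therefore $\partial\Sigma$ splits into closed curves $c_j$ with $\sum_j\|c_j\|=O(\beta)$.

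Fill these curves using Lemma \ref{Fill}. Together with $\Sigma$, the fillings form a compact mod $2$ cycle, which has even intersection number with every proper path. So a translate which crosses $\Sigma$ an odd number of times meets a filling. It avoids the sets $N_1(B)$. It must therefore meet one of the balls $N_{200}(y_i)$, or pass within $201$ of an endpoint of an edge of $\partial\Pi$. By \eqref{Meet} there are $O(\beta)$ such translates.

Let $e\in\Pi\setminus\partial\Pi$. For a translate counted by $\nu(e,p)$, all the edges of $W_p$ whose faces it crosses are near $e$, and so lie in $\Pi$. Hence it crosses $\Sigma$ an odd number of times. Different edges $e$ count different translates, so these edges contribute $O(\beta)$ to the left side of \eqref{Iso}. For $e\in\partial\Pi$ we have $\nu(e,p)\leq C_1\omega(e)$, by \eqref{Meet}. This proves the claim.

\emph{Step 4: A piece with small boundary modulo $\Gamma$.} Let $\eta>0$. By \eqref{Sum}, there is a finite union $E'$ of orbits of edges, containing all the $e_i$, such that the other orbits have total weight less than $\eta$. Let $E_0$ be the set of edges near an edge of $E'$. It too is a finite union of orbits.

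Choose isometric coordinates $\tau(e,\cdot):I_e\to\R$ for $e\in E_0$, invariantly under $\Gamma$. If $e,e'\in E_0$ are near, their coordinates on $I_e\cap I_{e'}$ differ by an isometry of $\R$. These isometries can be taken from a finite set $S$. The group generated by $S$ is virtually abelian. It therefore contains a non-empty finite set $\Phi$ such that $\Phi'=\{\phi\in\Phi:S\phi\not\subset\Phi\}$ has at most $\eta|\Phi|$ elements. For $t\in\R$ put
\[P_t=\{(e,p):e\in E_0,\ p\in I_e,\ \tau(e,p)\in\Phi t\}.\]
This is a finite union of $\Gamma$-orbits. For all but countably many $t$, the points $\phi t$ are distinct and every $p$ that occurs is generic. Let $\partial P_t$ consist of those $(e,p)\in P_t$ for which some $e'\in W_p$ near $e$ has $(e',p)\notin P_t$. For such a pair, either $e\notin E'$ or $\tau(e,p)\in\Phi't$. Using \eqref{Mass}, we find
\begin{align*}
\int_\R\ \sum_{\Gamma\backslash P_t}\nu(e,p)\,dt&=|\Phi|\,\ell,\\
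\int_\R\ \sum_{\Gamma\backslash\partial P_t}\omega(e)\,dt&\leq|\Phi|\,A\eta\Bigl(1+\sum_{e\in\Gamma\backslash E}\omega(e)\Bigr).
\end{align*}

If $\eta$ is small enough, then for a set of $t$ of positive measure the first integrand exceeds $C_2$ times the second. Fix such a $t$ outside the countable exceptional set, and split both sums according to the orbit of $p$. We obtain a generic point $p$, with stabiliser $G$, such that $Q=\{e:(e,p)\in P_t\}\subset W_p$ satisfies
\begin{equation}\label{Strict}
\sum_{e\in G\backslash Q}\nu(e,p)>C_2\sum_{e\in G\backslash\partial Q}\omega(e).
\end{equation}

\emph{Step 5: A finite piece.} A subgroup of index at most two in $G$ preserves both sides of $p$. Any two elements of this subgroup fix a common non-degenerate arc starting at $p$, and so they commute. Thus $G$ is amenable.

Let $Q_0$ be a set of representatives for the finite set $G\backslash Q$. Choose a finite set $S_0\subset G$ such that every edge of $Q$ near an edge of $Q_0$ lies in $S_0Q_0$. Given $\eta'>0$, there is a non-empty finite set $\Psi\subset G$ with $\psi S_0\subset\Psi$ for all but at most $\eta'|\Psi|$ of its elements $\psi$. The finite set $\Pi=\Psi Q_0$ satisfies
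\begin{align*}
\sum_{e\in\Pi}\nu(e,p)&=|\Psi|\sum_{e\in G\backslash Q}\nu(e,p),\\
\sum_{e\in\partial\Pi}\omega(e)&\leq|\Psi|\Bigl(\sum_{e\in G\backslash\partial Q}\omega(e)+\eta'\sum_{e\in Q_0}\omega(e)\Bigr).
\end{align*}
For small $\eta'$, \eqref{Strict} now contradicts \eqref{Iso}.
\end{proof}

\section{Bounding the Second Place}\label{SecBound}

\begin{convention}
We write $\mathcal M_g$ for the class of two-place manifolds of Heegaard genus at most $g$.
\end{convention}

\begin{lemma}\label{Thick}
The invariant trace fields of the manifolds in $\mathcal M_g$ have bounded degree. For each $\rho$, the number $\tr^2\gamma$ takes only finitely many values as $M$ ranges over $\mathcal M_g$, $x$ over the thick points and $\gamma$ over $L_\rho(x)$.
\end{lemma}

\begin{proof}
Put $R=\max\{\rho,R_0+4\}$. For $M\in\mathcal M_g$ and a thick point $x$, define
\[s(x)=\inf_{p\in X_v}\ \max_{\gamma\in L_R(x)}d(p,\gamma p),\qquad H=\sup_xs(x).\]
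As $M$ is compact, there are finitely many sets $L_R(x)$ up to conjugacy, so $H$ is finite. Choose points $p(x)\in X_v$ equivariantly, so that $L_R(x)$ moves $p(x)$ by at most $H+1$. Let $x$ and $y$ be thick points with $d(x,y)\leq2$. The pair given by Corollary \ref{Pair} at $x$ lies in both $L_R(x)$ and $L_R(y)$, so Lemma \ref{Liouville} gives
\begin{equation}\label{Lip}
d(p(x),p(y))+m\leq C_0(H+R_0+2).
\end{equation}

We claim that $H$ is bounded on $\mathcal M_g$. If not, take manifolds $\Gamma_n\backslash\h^3$ with $H_n\to\infty$, second places $v_n$ and maps $p_n$. Conjugate so that a fixed point $o$ is thick and has $s_n(o)\geq H_n/2$. Pass to a geometric limit $\Gamma_\infty$, and choose $V$ for this group as in Section \ref{SecTree}. Let $T$ be an ultralimit of the spaces $X_{v_n}$, based at $p_n(o)$, with the metrics divided by $H_n$. It is an $\R$-tree. Limits below are taken along the ultrafilter.

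Choose orbit representatives $y$ for $V$. Each is thick for $\Gamma_n$ when $n$ is large. To the point $\gamma y\in V$ we associate the sequence $\gamma_np_n(y)=p_n(\gamma_ny)$. If two points of $V$ are within distance $1$, then by \eqref{Lip} their sequences are eventually within $2C_0H_n$ of each other. The point $o$ lies in the closure of the thick set of $\Gamma_\infty$, so it is within $\epsilon$ of $V$. Using chains in $V$, we see that each of these sequences stays within $O(H_n)$ of $p_n(o)$. Hence $\Gamma_\infty$ acts on $T$ through its approximants. The sequences define an equivariant map $f:V\to T$, which satisfies the hypothesis of Theorem \ref{Tree} with $A=2C_0$.

Suppose that a non-abelian subgroup of $\Gamma_\infty$ fixes two points $(q_n)$ and $(q_n')$ of $T$. Being discrete and torsion-free, it is non-elementary, so it contains a free group $\langle a,b\rangle$ of rank two. Then $w(a_n,b_n)\neq1$ for large $n$. Lemma \ref{Liouville} applies with bounded displacement at $o$ and with $s/H_n\to0$. It gives $d(q_n,q_n')/H_n\to0$, so the two points coincide. Thus arc stabilisers are abelian.

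By Corollary \ref{Limit} and Theorem \ref{Tree}, every element of $\Gamma_\infty$ fixes a point of $T$. By Serre's lemma, so does every finitely generated subgroup. In particular, the finite set $L_R(o)\subset\Gamma_\infty$ has a common fixed point. For large $n$, every element of $\Gamma_n$ which moves $o$ by at most $R$ is an approximant of an element of this set. Hence $s_n(o)/H_n\to0$, a contradiction. This proves the claim.

By \eqref{Lip}, $m$ is bounded, and so $[k:\Q]$ is bounded. For $\gamma\in L_\rho(x)$, the absolute value of $\tr^2\gamma$ is at most $4e^\rho$ at $v_0$ and at most $4e^{H+1}$ at $v$. It is at most $4$ at the other infinite places and at most $1$ at the other finite places. So $\tr^2\gamma$ has bounded degree and height, and Northcott's theorem finishes the proof.
\end{proof}

\begin{theorem}\label{Traces}
For each $g$ and $L$, the closed geodesics of length at most $L$ in all the manifolds of $\mathcal M_g$ have only finitely many squared traces. In particular, the systoles of these manifolds have length bounded below in terms of $g$.
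\end{theorem}

\begin{proof}
Let $B\in\B$ be a tube of radius $r$, and take a thick point $x$ just outside it. Some non-trivial element $\gamma$ with the same axis as $B$ moves $x$ by at most $1$. The formula for the displacement of a loxodromic gives
\[\sinh\tfrac12\geq\sinh\tfrac12d(x,\gamma x)\geq\tfrac12\,|\tr^2\gamma-4|^{1/2}\sinh r.\]
By Lemma \ref{Thick}, $\tr^2\gamma$ lies in a finite set, and it is not $4$. So $r$ is at most some $r_0=r_0(g)$, and every point of $\h^3$ is within $r_0+1$ of a thick point. An element of translation length at most $L$ therefore lies in $L_{L+2r_0+2}(x)$ for some thick $x$, and Lemma \ref{Thick} applies again.
\end{proof}

From here we follow the argument that Biringer and Souto use for arithmetic manifolds. It rests on two results.

\begin{theorem}[Biringer--Souto \cite{BS}]\label{BSthm}
Let $M_n$ be pairwise non-isometric closed orientable hyperbolic $3$-manifolds whose fundamental groups have bounded rank and whose injectivity radii are bounded below. Then, for a suitable choice of base points, a subsequence converges geometrically to a doubly degenerate manifold homeomorphic to the product of a closed surface with $\R$.
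\end{theorem}

\begin{theorem}[Thurston, Canary \cite{Ca}]\label{Cover}
Let $\Lambda$ be a doubly degenerate closed surface subgroup of a torsion-free cocompact lattice $\Gamma<\PSL(2,\C)$. Then some finite index subgroup of $\Lambda$ is the fibre group of a fibration of a finite cover of $\Gamma\backslash\h^3$.
\end{theorem}

We also use two standard facts. First, an irreducible tuple in $\SL(2,\C)$ is determined up to conjugacy by the traces of the products of at most three of its entries. Second, the normaliser of a non-elementary discrete subgroup of $\PSL(2,\C)$ is discrete.

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that $M_n=\Gamma_n\backslash\h^3$ are pairwise incommensurable manifolds in $\mathcal M_g$. Their groups have rank at most $g$. By Theorems \ref{Traces} and \ref{BSthm}, we may assume that the $\Gamma_n$ converge geometrically to a doubly degenerate surface group $\Lambda$.

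Lift a finite generating tuple of $\Lambda$ to $\SL(2,\C)$, and lift its approximants so that they converge to it. The trace of a fixed word in the approximants converges. By Theorem \ref{Traces} it takes finitely many values, so it is eventually constant. Hence the approximating tuples are eventually conjugate to their limit. After conjugating and discarding finitely many terms, we have $\Lambda<\Gamma_n$ for every $n$.

By Theorem \ref{Cover}, a finite index subgroup $\Gamma_n'<\Gamma_n$ normalises a finite index subgroup $\Lambda_n<\Lambda$. Put $\Lambda'=\Lambda_1\cap\Lambda_2$. For $n=1,2$, the group $\Gamma_n'$ permutes the finitely many subgroups of $\Lambda_n$ of any given index, so a finite index subgroup of it normalises $\Lambda'$. The normaliser of $\Lambda'$ is thus a discrete group containing finite index subgroups of both lattices $\Gamma_1$ and $\Gamma_2$. So $M_1$ and $M_2$ are commensurable, a contradiction.
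\end{proof}

\begin{remark}
The restriction to two places is essential to our proof of Lemma \ref{Liouville}. With a third unbounded place, a small value of $|\theta|_v$ could be offset by a large value there, and we could no longer conclude that arc stabilisers are abelian. This is why the general question in the introduction remains open here.
\end{remark}

\section{The Fibred Case}\label{SecFibred}

\begin{defn}[Cyclic Commensurability]
Two surface bundles over the circle are \emph{cyclically commensurable} if they become isomorphic after being pulled back to finite covers of their base circles.
\end{defn}

\begin{proof}[Proof of Theorem \ref{Bundles}]
A bundle $M=\Gamma\backslash\h^3$ as in the statement lies in $\mathcal M_{2g+1}$. Its fibre is homotopic to a pleated surface, and so to a $\pi_1$-injective $1$-Lipschitz map from a hyperbolic surface of genus $g$. By Theorem \ref{Traces}, the systole of this surface is bounded below in terms of $g$. By Mumford's compactness theorem, its fundamental group is generated by $2g$ based loops of length bounded in terms of $g$. Apply Theorem \ref{Traces} to the products of at most three of these loops. It follows that the fibre group $\Lambda$ lies in one of finitely many conjugacy classes of subgroups of $\PSL(2,\C)$.

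Suppose that two such bundles, with groups $\Gamma$ and $\Gamma'$, have the same fibre group $\Lambda$. Both lattices lie in the normaliser of $\Lambda$, which is discrete. So $\Gamma\cap\Gamma'$ has finite index in each of them. It contains $\Lambda$, and therefore defines a common cover which is pulled back from each base circle.
\end{proof}

\end{document}
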